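# Gibbs samplers on the sphere with arbitrary blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every Gibbs sampler on the unit sphere of $\mathbb R^n$ mixes in total variation within $O(\log n)$ relaxation times of its second moments. The blocks may be arbitrary subspaces of dimension at least two, and the updates may be interlaced with arbitrary orthogonal maps. The proof has two stages: a non-Markovian coupling of nearby starting points, and an integration by parts. We apply the result to unitary evolutions with random phases and to harmonic networks with collisions.

## 1. Introduction

Suppose that a random linear dynamics conserves energy. If we know how long its covariance matrix takes to reach equilibrium, do we know how long the whole distribution takes? The covariance solves a closed linear equation, and in kinetic theory and quantum dynamics it is often the only quantity that can be computed.

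The basic example is Kac's walk [10], which rotates two random coordinates of a unit vector through a uniform angle. Its spectral gap was found in [8, 3]. Smith [20] introduced a two-stage non-Markovian coupling to find the mixing time of the analogous sampler on the simplex. Pillai and Smith [16] adapted it to show that Kac's walk mixes in order $n\log n$ steps; see [7] for cutoff and [13] for a parallel version. For coordinate blocks chosen from any weighted graph or hypergraph, the spectral gap is comparable to that of a single random walk [11, 2]. On any connected graph, the simplex sampler mixes within a logarithmic factor of the mixing time of that walk [4].

These total variation bounds and comparison theorems rely on the squared coordinates forming a Markov chain with a simple update rule. That structure is lost when the blocks are not aligned with one basis, or when a Hamiltonian flow acts between updates. Apart from highly symmetric models, such as those in [3, 18], we know of no comparable results in that setting. This paper removes the coordinate assumption.

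Let $E\subset\mathbb R^n$ be a subspace of dimension at least two. Write $P$ for the orthogonal projection onto $E$, and $Q=I-P$. To *refresh* a unit vector $x$ along $E$ is to keep $Qx$ and replace $Px$ by a uniform vector of the same length in $E$. A *schedule* is a finite list $\sigma=(E_1,\dots,E_m;U)$ of such subspaces, with $m\ge0$, together with an orthogonal matrix $U$.

Fix any probability law on schedules. In one step of our chain we draw an independent schedule, refresh along $E_1,\dots,E_m$ in turn, and apply $U$. Call the transition kernel $K$. The uniform law $\pi$ on the sphere is stationary, and we put
$$d(t)=\sup_x\|K^t(x,\cdot)-\pi\|_{\rm TV},\qquad t_{\rm mix}=\inf\{t:d(t)\le 1/4\}.$$

Second moments evolve by the following maps on symmetric matrices:
$$\Phi_EX=QXQ+\frac{\operatorname{tr}(PX)}{\dim E}\,P,\qquad \Phi_\sigma X=U(\Phi_{E_m}\cdots\Phi_{E_1}X)U^T .$$
Let $|X|$ be the Hilbert–Schmidt norm. Define $\tau$ as the least $k$ such that, for independent schedules,
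$$\mathbb E|\Phi_{\sigma_k}\cdots\Phi_{\sigma_1}X|^2\le\tfrac12|X|^2\quad\text{for all traceless symmetric }X.$$

**Theorem 1.1 (Mixing time).** *There are absolute constants $c,C>0$ such that, for every $n\ge2$ and every law on schedules with $\tau<\infty$,*
$$d(t)\le Cn^7e^{-ct/\tau}.$$
*In particular, $t_{\rm mix}=O(\tau\log n)$.*

In continuous time the comparison goes both ways. Let $A$ be an antisymmetric matrix and $\rho$ a finite measure on subspaces of dimension at least two. Follow the flow $\dot x=Ax$, and refresh at the points of a Poisson process of intensity $dt\,\rho(dE)$. Then $\mathbb E[x_tx_t^T]=e^{t\mathcal L}(x_0x_0^T)$, where
$$\mathcal LX=AX-XA-\int(X-\Phi_EX)\,\rho(dE).$$
Let $t_2$ be the first time at which $|e^{t\mathcal L}X|\le\frac12|X|$ for all traceless symmetric $X$.

**Theorem 1.2 (Continuous time).** *For all $n\ge 2$, $A$ and $\rho$,*
$$t_2/4\le t_{\rm mix}\le Ct_2\log n .$$
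*If $A=0$, the spectral gap $\gamma$ on $L^2(\pi)$ and the gap $\gamma_2$ on quadratic forms satisfy $c\gamma_2\le\gamma\le\gamma_2$. The constants are absolute.*

The logarithm cannot be removed, as Kac's walk shows. We do not compute the constants.

Sections 2–5 prove Theorem 1.1, and Section 6 gives lower bounds. Section 7 proves Theorem 1.2 and gives two applications:

- For every unitary $U\in U(N)$, a state evolving under $U$ and random phases mixes within $O(\log N)$ relaxation times of the classical chain $(|U_{ij}|^2)$.
- An isolated pinned harmonic chain of $N$ particles, with Kac collisions and arbitrary bounded disorder, mixes in time $O(N^2\log N)$.

## 2. Notation, basic lemmas and strategy

We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, $\|\cdot\|$ for the operator norm, and $X^\circ$ for the traceless part of $X$. Unless stated otherwise, $c$ and $C$ are absolute constants that may change from line to line.

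*Until the end of Section 5, all the subspaces are planes.* We realize a refresh by the matrix $R=Q+O$. Here $O$ is Haar distributed on the full orthogonal group of $E$ and vanishes on $E^\perp$. Thus
$$\mathbb EO=0,\qquad \mathbb E\langle a,Ob\rangle\langle a',Ob'\rangle=\tfrac12\langle Pa,Pa'\rangle\langle Pb,Pb'\rangle. \tag{2.1}$$
The map $\Phi_EX=\mathbb E[RXR^T]$ is an orthogonal projection on symmetric matrices.

For a given schedule, let $P_t,Q_t,O_t,R_t,\Phi_t$ be the objects belonging to $E_t$, and set
$$V=UR_m\cdots R_1,\qquad V_{<t}=R_{t-1}\cdots R_1,\qquad V_{>t}=UR_m\cdots R_{t+1},$$
$$D=UQ_m\cdots Q_1,\qquad B_t=P_tQ_{t-1}\cdots Q_1,\qquad Y_t=V_{>t}P_tV_{>t}^T,$$
$$p_t=\tfrac12|B_t|^2,\qquad q_t=\tfrac12|Q_m\cdots Q_{t+1}P_t|^2 .$$
Both $p_t$ and $q_t$ lie in $[0,1]$. For Kac's walk, $2p_t$ counts the coordinates updated for the first time at move $t$, and $2q_t$ counts those updated for the last time.

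Several consecutive schedules form a single schedule, since orthogonal maps can be moved to the end by rotating the planes.

**Lemma 2.1 (Rounds).** *For each $\varepsilon\in(0,\frac14]$ there is $\ell=\ell(\varepsilon)$ such that the schedule formed by $\ell\tau$ steps satisfies*
$$\mathbb E|\Phi_\sigma X|^2\le\tfrac12|X|^2\ \text{ for traceless }X,\qquad \mathbb E[D^TD]\preceq\varepsilon I. \tag{2.2}$$

*Proof.* Take $\tau$ steps and a unit vector $v$. Since $\Phi_\sigma(vv^T)\succeq Dvv^TD^T$,
$$\mathbb E|Dv|^4\le\mathbb E|\Phi_\sigma(vv^T)|^2\le\tfrac1n+\tfrac12\big(1-\tfrac1n\big)\le\tfrac34 .$$
Hence $\mathbb E[D^TD]\preceq(3/4)^{1/2}I$. Both bounds multiply over independent schedules. ∎

We call such a group of steps a *round*. From now on $V,D,B_t,\dots$ refer to a round, and superscripts denote independent rounds. In the next two lemmas the schedule is fixed.

**Lemma 2.2 (First and last visits).** *We have*
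$$V=D+\sum_tV_{>t}O_tB_t,\qquad \sum_tB_t^TB_t=I-D^TD. \tag{2.3}$$
*Suppose that $z_0$ is fixed and $z_t=R_t(z_{t-1}+g_t)$, where $g_t\in E_t$ is a bounded function of $R_1,\dots,R_{t-1}$. Then*
$$\mathbb E|z_m|^2=|Dz_0|^2+\sum_tq_t\,\mathbb E|P_tz_{t-1}+g_t|^2. \tag{2.4}$$
*In particular,*
$$\sum_tq_t\,\mathbb E[V_{<t}^TP_tV_{<t}]=I-D^TD,\qquad 2\sum_tq_t=n-|D|^2. \tag{2.5}$$

*Proof.* Both sums in (2.3) telescope. The process $Q_m\cdots Q_{t+1}z_t$ is a martingale with increments $Q_m\cdots Q_{t+1}O_t(P_tz_{t-1}+g_t)$, so (2.1) gives (2.4). Taking $g_t=0$ gives (2.5). ∎

**Lemma 2.3 (Hardy inequality).** *Let $w_t$ be real numbers, with $w_t=0$ whenever $p_t=0$. With the convention $0/0=0$,*
$$\mathbb E\Big|\sum_tw_tY_t\Big|^2\le8\sum_t\frac{w_t^2}{p_t}.$$

*Proof.* Split $\Phi_t=\Phi_t^0+\Phi_t^1$, where $\Phi^0_tX=Q_tXQ_t$ and $\Phi^1_tX=\frac12\operatorname{tr}(P_tX)P_t$. Define a nonnegative measure on $\{0,1\}^m$ by
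$$\eta(\omega)=\operatorname{tr}(\Phi_m^{\omega_m}\cdots\Phi_1^{\omega_1}I).$$
Each $\Phi_t$ fixes $I$ and preserves the trace. Therefore $\eta(\omega_t=1)=2=|Y_t|^2$, and for $s<t$,
$$\eta(\omega_s=\omega_t=1)=\operatorname{tr}(P_t\,\Phi_{t-1}\cdots\Phi_{s+1}P_s)=\mathbb E\operatorname{tr}(Y_sY_t).$$
With $S_t=\sum_{s\ge t}w_s\omega_s$, the quantity to be bounded is thus $H=\int S_1^2\,d\eta$.

Now $\Phi^1_t\Phi^0_{t-1}\cdots\Phi^0_1I=p_tP_t$, while $\Phi^1_t\Phi_{t-1}\cdots\Phi_1I=P_t$. Splitting according to the first $t$ with $\omega_t=1$ gives
$$H=\sum_tp_t\int\omega_tS_t^2\,d\eta .$$
On the other hand, $S_1^2=\sum_t(S_t^2-S_{t+1}^2)\le2\sum_tw_t\omega_tS_t$. By Cauchy–Schwarz, $H\le2\big(2\sum_tw_t^2/p_t\big)^{1/2}H^{1/2}$. ∎

Let $G(X)$ be a quadratic form on symmetric matrices, with associated bilinear form $G(X,Y)$. Put
$$\|G\|_0=\sup\{|G(X)|:\operatorname{tr}X=0,\ |X|=1\}.$$
The *pull-back* of $G$ by a random orthogonal matrix $W$ is $G^W(X)=\mathbb E\,G(WXW^T)$.

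Given a plane $E$ and a symmetric $X$, we can choose an orthonormal basis $e_1,e_2$ of $E$ such that $X=\Phi_EX+X_1+X_2$, with
$$X_1=s(e_1e_2^T+e_2e_1^T),\qquad X_2=\sum_{i=1}^2(e_ib_i^T+b_ie_i^T),\qquad b_i\perp E.$$
Both $RX_1R^T$ and $RX_2R^T$ have mean zero. Replacing $O$ by $-O$ fixes the first and negates the second. Hence
$$G^R(X)-G(\Phi_EX)=G^R(X_1)+G^R(X_2),\qquad |X-\Phi_EX|^2=2s^2+2\sum_i|b_i|^2. \tag{2.6}$$

**Lemma 2.4 (Iteration).** *Let $\mathcal C$ be a class of forms closed under pull-backs, and let $0\le\theta<1$ and $a\ge0$. Suppose that, for every $G\in\mathcal C$, every plane $E$ and every traceless $X$,*
$$|G^R(X)-G(\Phi_EX)|\le(\theta\|G\|_0+a)\,|X-\Phi_EX|^2 .$$
*If $W$ is the product of $k$ rounds and $G\in\mathcal C$, then*
$$\|G^W\|_0\le\frac a{1-\theta}+\Big(\frac{1+\theta}2\Big)^k\|G\|_0 .$$

*Proof.* Suppose $\|G\|_0\le\Lambda=a/(1-\theta)+e$ with $e\ge0$, and put $\Lambda'=\theta\Lambda+a\le\Lambda$. Fix the schedule of one round, and let $G_t$ be the pull-back of $G$ by $V_{>t}$. We claim that, for traceless $X$,
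$$|G_t(X)|\le\Lambda'|X|^2+(\Lambda-\Lambda')\,|\Phi_m\cdots\Phi_{t+1}X|^2 .$$
This holds for $t=m$. If it holds for $t$, then $\|G_t\|_0\le\Lambda$. The hypothesis and the identity $|X|^2=|\Phi_tX|^2+|X-\Phi_tX|^2$ then give it for $t-1$.

Take $t=0$ and average over the schedule, using (2.2). This gives
$$\|G^V\|_0\le\frac{\Lambda+\Lambda'}2=\frac a{1-\theta}+\frac{1+\theta}2\,e.$$
Now iterate. ∎

Here is an informal outline of the proof. As in [20], we first make two copies of the chain close, and then turn closeness into a total variation bound.

In the first stage the copies differ by an infinitesimal vector $v$. Following Oliveira [15], we shift the angle of a rotation so as to cancel part of $v$. We scale this shift by the last-visit weight $q_t$. Thus, like the subset coupling of [20], our coupling looks at the future of the schedule. It removes a fixed fraction of $|v|^2$ in a bounded number of rounds, provided that the state and $v$ are both spread out.

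With no preferred basis, "spread out" has to be defined by the dynamics itself. Section 3 constructs a function $F$ that plays the role of $n\sum_iv_i^4$.

## 3. Fourth moments

Call a finite measure $\nu$ on the sphere *isotropic* if $\int uu^T\,d\nu=I$. A measure with $\int uu^T\,d\nu\preceq I$ is dominated by an isotropic one, as we see by adding point masses. For isotropic $\nu$, put
$$G_\nu(X)=\int\langle u,Xu\rangle^2\,d\nu,\qquad \lambda(\nu)=\|G_\nu\|_0 .$$
We have $\lambda(\nu)\le1$, because $\langle u,Xu\rangle^2\le\langle u,X^2u\rangle$. Also
$$G_\nu(X,Y)=\tfrac1n\operatorname{tr}X\operatorname{tr}Y+G_\nu(X^\circ,Y^\circ). \tag{3.1}$$
The pull-back $G_\nu^W$ is the form of the isotropic measure $\nu^W$ obtained by sending $u$ to $W^Tu$ and averaging over $W$.

**Lemma 3.1 (Concentration).** *If $\nu$ is isotropic and $W$ is the product of $k$ rounds, then*
$$\lambda(\nu^W)\le\lambda_k:=\frac8n+\Big(\frac78\Big)^k .$$

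*Proof.* Write $G=G_\nu$ and $\lambda=\lambda(\nu)$. Averaging over $O$ in (2.6) gives
$$G^R(X)-G(\Phi_EX)=\tfrac12s^2G(P)+2\sum_iG(P,b_ib_i^T)\ge0 .$$
By (3.1), $G(P)\le4/n+2\lambda$.

The form $G(X^\circ,Y^\circ)$ has spectrum in $[0,\lambda]$. It therefore differs from $\frac\lambda2\operatorname{tr}(XY)$ by at most $\frac\lambda2|X||Y|$. Since $\operatorname{tr}(Pb_ib_i^T)=0$, we get
$$G(P,b_ib_i^T)\le\Big(\frac2n+\frac\lambda{\sqrt2}\Big)|b_i|^2 .$$
So Lemma 2.4 applies with $\theta=3/4$ and $a=2/n$. ∎

**Lemma 3.2 (Spreading).** *There is a convex function $F$ on $\mathbb R^n$, homogeneous of degree four, with $0\le F(v)\le2n|v|^4$, such that*
$$n\,\mathbb E\sum_t\frac{|B_tv|^4}{p_t}\le2F(v). \tag{3.2}$$
*Moreover, for an absolute constant $C_1$, the product $W$ of $k$ rounds satisfies*
$$\mathbb EF(Wv)\le C_1(7/8)^kF(v)+C_1|v|^4. \tag{3.3}$$

*Proof.* Diagonalize $B_t^TB_t=\sum_{i=1}^2\beta_{ti}f_{ti}f_{ti}^T$, so that $\beta_{t1}+\beta_{t2}=2p_t$. Set
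$$\nu_0=\mathbb E\sum_{t,i}\beta_{ti}\delta_{f_{ti}},\qquad F_0(v)=n\int\langle u,v\rangle^4\,d\nu_0 .$$
By (2.3), $\int uu^T\,d\nu_0\preceq I$, and so $F_0(v)\le n|v|^4$. By Cauchy–Schwarz, (3.2) holds with $F_0$ in place of $F$.

Let $D_j=D^{(j)}\cdots D^{(1)}$, with $D_0=I$, and define
$$F(v)=\sum_{j\ge0}2^j\,\mathbb EF_0(D_jv).$$
Then $F(v)=n\int\langle u,v\rangle^4\,d\nu_F$, where $\nu_F$ is obtained by placing weight $2^j|D_j^Tu|^4$ at the direction of $D_j^Tu$. By (2.2),
$$\int uu^T\,d\nu_F\preceq\sum_j2^j\,\mathbb E[D_j^TD_j]\preceq2I .$$
Hence $\nu_F\le2\nu$ for some isotropic $\nu$. This proves everything except (3.3).

Consider one round, and put $Z=\sum_t|B_tv|^2Y_t$. By (2.3),
$$\langle u,(V-D)v\rangle=\sum_t\langle V_{>t}^Tu,O_tB_tv\rangle .$$
The terms are martingale differences when $O_m,O_{m-1},\dots$ are revealed in that order. The sum of their squares is at most $\langle u,Zu\rangle$. Burkholder's inequality $\mathbb E(\sum d_t)^4\le C\,\mathbb E(\sum d_t^2)^2$ for martingale differences [6, Theorem 2.10] gives
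$$\mathbb E\langle u,(V-D)v\rangle^4\le C\,\mathbb E\langle u,Zu\rangle^2 .$$
We have $\operatorname{tr}Z\le2|v|^2$, and Lemma 2.3 gives $\mathbb E|Z|^2\le16F_0(v)/n$. So, by (3.1), every isotropic $\nu'$ satisfies
$$n\int\mathbb E\langle u,(V-D)v\rangle^4\,d\nu'\le C\big(|v|^4+\lambda(\nu')F_0(v)\big). \tag{3.4}$$

Now expand
$$Wv=D_kv+\sum_{j=1}^k\xi_j,\qquad \xi_j=V^{(k)}\cdots V^{(j+1)}(V^{(j)}-D^{(j)})D_{j-1}v .$$
The definition of $F$ gives $\mathbb EF(D_kv)\le2^{-k}F(v)$. For $\xi_j$, apply (3.4) with $\nu'$ the pull-back of $\nu$ by $k-j$ rounds. Using Lemma 3.1 and $F_0\le n|\cdot|^4$,
$$\mathbb EF(\xi_j)\le C\Big(\mathbb E|D_{j-1}v|^4+(\tfrac78)^{k-j}\,\mathbb EF_0(D_{j-1}v)\Big)\le C\Big(4^{-j}|v|^4+(\tfrac78)^{k-j}2^{-j}F(v)\Big).$$
The map $\xi\mapsto(\mathbb EF(\xi))^{1/4}$ is an $L^4$ seminorm. Summing the fourth roots proves (3.3). ∎

## 4. First stage: contraction

An *epoch* consists of $k\ge1$ passive rounds followed by one active round. We follow a state $x$ and a tangent vector $v\perp x$. In a passive round, both are multiplied by $V$.

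In the active round, let $J_t$ be a rotation of $E_t$ through a right angle, extended by zero on $E_t^\perp$. Put $x_t=R_tx_{t-1}$ and
$$a_t=\frac{J_tx_{t-1}}{(|P_tx_{t-1}|^2+1/n)^{1/2}},\qquad y_t=\langle a_t,v_{t-1}\rangle,\qquad v_t=R_t(v_{t-1}-q_ty_ta_t).$$
At the end of the round, apply $U$ to both vectors. This evolution is linear in $v$ and keeps $v\perp x$. Since $|a_t|\le1$,
$$|v_t|^2\le|v_{t-1}|^2-q_ty_t^2. \tag{4.1}$$
Let $(x^{(j)},v^{(j)})$ be the pair after $j$ epochs, and let $K_*$ be the kernel of one epoch.

**Proposition 4.1 (Contraction).** *The parameters $\varepsilon$ and $k$ can be chosen so that an epoch has at most $C\tau$ steps and, for an absolute constant $r<1$,*
$$\mathbb E|v^{(j)}|^4\le Cnr^j|v|^4. \tag{4.2}$$
*Consequently, for every $C^1$ function $f$ on the sphere,*
$$\|\nabla K_*^jf\|_\infty\le C(nr^j)^{1/4}\|\nabla f\|_\infty. \tag{4.3}$$

We first compare with the uncorrected evolution. Let $\bar v_t$ be the tangent vector obtained without the corrections, and set
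$$\bar y_t=\langle a_t,\bar v_{t-1}\rangle,\qquad \mathcal O(x,v)=\mathbb E\sum_tq_t\bar y_t^2 ,$$
where the sum runs over the active round of the first epoch.

**Lemma 4.2 (Comparison).** *We have*
$$\mathbb E|v^{(1)}|^2\le|v|^2-\tfrac19\mathcal O(x,v),\qquad \mathbb EF(v^{(1)})\le\mathbb EF(\bar v^{(1)}).$$

*Proof.* Condition on the passive rounds and on the schedule of the active round.

The difference $z_t=\bar v_t-v_t$ satisfies the recursion of Lemma 2.2, with $z_0=0$ and $g_t=q_ty_ta_t$. Put $w_t=P_tz_{t-1}+g_t$. Then
$$|z_t|^2-|z_{t-1}|^2=2\langle g_t,w_t\rangle-|g_t|^2\le2q_t|y_t||w_t| .$$
Together with (2.4), this gives $\mathbb E\sum q_t|w_t|^2\le2\,\mathbb E\sum q_t|y_t||w_t|$. Hence
$$\mathbb E\sum q_t|w_t|^2\le4\,\mathbb E\sum q_ty_t^2 .$$
Since $\bar y_t=(1-q_t|a_t|^2)y_t+\langle a_t,w_t\rangle$, we have $|\bar y_t|\le|y_t|+|w_t|$. Therefore $\mathbb E\sum q_t\bar y_t^2\le9\,\mathbb E\sum q_ty_t^2$, and (4.1) proves the first claim.

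For the second claim, the function $v\mapsto\mathbb EF(V_{>t}R_tv)$ is convex and invariant under the orthogonal group of $E_t$. For fixed $Q_tv$, it is therefore a nondecreasing function of $|P_tv|$. The correction at move $t$ keeps $Q_tv$ and does not increase $|P_tv|$. So $\mathbb EF(V_{>t}v_t)$ is nonincreasing in $t$. Compare $t=m$ with $t=0$. ∎

To bound $\mathcal O$ from below, define a measure $\mu$ on orthonormal pairs $(u_1,u_2)$ by
$$\mu=\mathbb E\sum_t2q_t\cdot\big(\text{uniform law on orthonormal bases of }V_{<t}^TE_t\big).$$
By (2.2) and (2.5), its mass $|\mu|$ lies in $[n/2,n]$, and
$$\int u_1u_1^T\,d\mu=I-\mathbb E[D^TD]. \tag{4.4}$$

Let $v^1=x$ and $v^2=v$ be orthonormal. Draw $(u_1,u_2)$ from $\mu/|\mu|$, independently of the product $W$ of the $k$ passive rounds. Define a $2\times2$ matrix by $M_{ij}=\sqrt n\,\langle u_i,Wv^j\rangle$. Then
$$\mathcal O(x,v)=\frac{|\mu|}{2n}\,\mathbb E\frac{(\det M)^2}{1+M_{11}^2+M_{21}^2}\ \ge\ \frac14\,\mathbb E\frac{(\det M)^2}{1+M_{11}^2+M_{21}^2}. \tag{4.5}$$

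**Lemma 4.3 (Large dimensions).** *There are absolute constants $\varepsilon_0\in(0,\frac14]$ and $c_0\in(0,1]$ with the following property. Take $\varepsilon=\varepsilon_0$. If $x,v$ are orthonormal, $F(x),F(v)\le L$ and $\lambda_{k-1}L\le\varepsilon_0$, then $\mathcal O(x,v)\ge c_0$.*

*Proof.* We work with a general $\varepsilon$, assume $\lambda_{k-1}L\le\varepsilon$, and show that $M$ is nearly Gaussian.

Put $\tilde u_i=(V^{(k)}\cdots V^{(2)})^Tu_i$. All unit linear combinations of $\tilde u_1,\tilde u_2$ with fixed coefficients have the same law. By (4.4) and Lemma 3.1, this law is at most $\frac2n\nu$, with $\nu$ isotropic and $\lambda(\nu)\le\lambda_{k-1}$.

Apply (2.3) to the first round. This writes $M=M^0+\sum_t\Delta^t$, where
$$M^0_{ij}=\sqrt n\,\langle\tilde u_i,Dv^j\rangle,\qquad \Delta^t_{ij}=\sqrt n\,\langle V_{>t}^T\tilde u_i,O_tB_tv^j\rangle .$$
It is a martingale if we first reveal $\tilde u_1,\tilde u_2$ and the schedule, and then $O_m,O_{m-1},\dots$. We make three estimates.

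First, $\mathbb E(M^0_{ij})^2\le2\,\mathbb E|Dv^j|^2\le2\varepsilon$.

Second, by (2.1), the predictable covariation of the entries $ij$ and $i'j'$ is $\frac n2\langle\tilde u_i,Z\tilde u_{i'}\rangle$, where $Z=\sum_t\langle B_tv^j,B_tv^{j'}\rangle Y_t$. By (2.3), this equals
$$\delta_{ii'}\big(\delta_{jj'}-\langle Dv^j,Dv^{j'}\rangle\big)+\tfrac n2\langle\tilde u_i,Z^\circ\tilde u_{i'}\rangle .$$
Lemma 2.3 and (3.2) give $\mathbb E|Z|^2\le CL/n$. The matrix $Z$ is independent of $(\tilde u_1,\tilde u_2)$. Polarizing when $i\ne i'$, we obtain
$$\mathbb E\big(n\langle\tilde u_i,Z^\circ\tilde u_{i'}\rangle\big)^2\le Cn\lambda_{k-1}\mathbb E|Z|^2\le C\varepsilon .$$
So the covariation matrix is within $C\sqrt\varepsilon$ of the identity in $L^1$.

Third, $(\Delta^t_{ij})^2\le n\langle\tilde u_i,Y_t\tilde u_i\rangle|B_tv^j|^2$. By (3.1), (3.2) and $p_t\le1$,
$$\mathbb E\sum_t(\Delta^t_{ij})^4\le2n\Big(\frac4n+2\lambda_{k-1}\Big)\,\mathbb E\sum_t|B_tv^j|^4\le C\varepsilon .$$

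We use the martingale central limit theorem in the following form ([6, Corollary 3.1], with constant limiting variance and the Cramér–Wold device). Consider a sequence of $\mathbb R^4$-valued martingales. Suppose that the initial values tend to $0$ and the predictable covariations tend to the identity, both in probability, and that the expected sums of fourth powers of the increments tend to $0$. Then the terminal values converge in law to a standard Gaussian. An almost surely finite number of steps is allowed, by truncation.

Hence, along any sequence of instances with $\varepsilon\to0$, the matrix $M$ converges in law to a matrix of independent standard Gaussians. The function
$$h(M)=\min\Big\{1,\frac{(\det M)^2}{1+M_{11}^2+M_{21}^2}\Big\}$$
is bounded and continuous, and its Gaussian mean $h_0$ is positive. So there is an absolute $\varepsilon_0$ for which every instance has $\mathbb Eh(M)\ge h_0/2$. By (4.5), we may take $c_0=h_0/8$. ∎

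Since $\lambda_{k-1}\ge8/n$, this lemma is useful only for large $n$.

**Lemma 4.4 (Bounded dimensions).** *For every $n\ge2$ there are $\varepsilon$, $k$ and $c_n>0$, depending only on $n$, such that $\mathcal O(x,v)\ge c_n$ for all orthonormal $x,v$.*

*Proof.* For a signed measure $\zeta$ of total mass zero on orthonormal pairs, put
$$G(X)=2\int\det\big(\langle u_i,Xu_j\rangle\big)_{i,j\le2}\,d\zeta,\qquad S=\int(u_1u_1^T+u_2u_2^T)\,d\zeta .$$
Expanding the determinant gives
$$G(aa^T,bb^T)=\int\big(\langle u_1,a\rangle\langle u_2,b\rangle-\langle u_2,a\rangle\langle u_1,b\rangle\big)^2d\zeta,$$
$$G(ab^T+ba^T)=-2G(aa^T,bb^T),\qquad G(I,X)=\operatorname{tr}(SX).$$
Let $\mathcal C$ be the class of these forms with $|S|\le4\varepsilon$. It is closed under pull-backs, and its members satisfy
$$|G(X,Y)-G(X^\circ,Y^\circ)|\le8\varepsilon|X||Y|. \tag{4.6}$$

For such a form, (2.1) and (2.6) give
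$$G^R(X)-G(\Phi_EX)=-s^2G(P)-\sum_iG(P,b_ib_i^T).$$
By (4.6),
$$|G(P)|\le2\big(1-\tfrac2n\big)\|G\|_0+16\varepsilon,\qquad |G(P,b_ib_i^T)|\le\sqrt2\,(\|G\|_0+8\varepsilon)|b_i|^2 .$$
So Lemma 2.4 applies with $\theta=1-\frac1{2n}$ and $a=8\varepsilon$.

Take $\zeta$ to be $\mu/|\mu|$ minus the uniform law on orthonormal pairs. By (4.4), its form lies in $\mathcal C$, and $\|G\|_0\le2$. Evaluating $G^W(xx^T,vv^T)$ gives
$$\Big|\frac{\mathbb E(\det M)^2}{n^2}-\frac2{n(n-1)}\Big|\le(16n+8)\varepsilon+2\Big(1-\frac1{4n}\Big)^k .$$
Choose $\varepsilon$ and $k$ so that the right side is at most $n^{-2}$. Then $\mathbb E(\det M)^2\ge1$. The denominator in (4.5) is at most $1+n$, and the lemma follows. ∎

*Proof of Proposition 4.1.* Put $c_1=c_0/9$, $\beta=c_1/(4C_1)$ and $L=4/\beta$. Choose absolute constants $k$ and $n_0$ such that $C_1(7/8)^{k+1}\le\frac12$, and such that $\lambda_{k-1}L\le\varepsilon_0$ for all $n\ge n_0$.

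Suppose first that $n\ge n_0$, and take $\varepsilon=\varepsilon_0$. Define
$$\Psi(x,v)=|v|^4+\Theta(x,v),\qquad \Theta(x,v)=\beta F(v)+\beta F(x)|v|^4 .$$
By (3.3), Lemma 4.2 and the bound $|v^{(1)}|\le|v|$,
$$\mathbb E\Psi(x^{(1)},v^{(1)})\le\mathbb E|v^{(1)}|^4+\tfrac12c_1|v|^4+\tfrac12\Theta(x,v). \tag{4.7}$$
There are two cases.

- If $\Theta\le4|v|^4$, then $F(x)\le L$ and $F(v/|v|)\le L$. Lemmas 4.2 and 4.3 give $\mathbb E|v^{(1)}|^4\le(1-c_1)|v|^4$. So (4.7) is at most $(1-c_1/2)\Psi$.
- If $\Theta>4|v|^4$, then (4.7) is at most $\frac32|v|^4+\frac12\Theta\le\frac34\Psi$.

Since $|v|^4\le\Psi\le Cn|v|^4$, iteration proves (4.2).

For each of the finitely many $n<n_0$, use the parameters of Lemma 4.4 instead. Then Lemma 4.2 gives $\mathbb E|v^{(1)}|^4\le(1-c_n/9)|v|^4$, and (4.2) follows again.

It remains to prove (4.3). The derivative of $K_*^jf$ at $x$ in the direction $v$ is $\mathbb E\langle\nabla f(x^{(j)}),\bar v^{(j)}\rangle$. The difference $\bar v^{(j)}-v^{(j)}$ is a sum with one term for each active move. The term for move $t$ is a scalar multiple of the derivative of $x^{(j)}$ under the change $R_t\mapsto R_te^{\vartheta J_t}$, at $\vartheta=0$. The scalar depends only on the schedules and on the earlier rotations.

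Haar measure is invariant under this change, so each term contributes zero to the expectation. The terms are absolutely summable by (2.5). Thus the derivative equals $\mathbb E\langle\nabla f(x^{(j)}),v^{(j)}\rangle$, and (4.2) gives (4.3). ∎

## 5. Second stage: smoothing

We now absorb a small displacement exactly, by perturbing many angles at once. Such perturbations are used for Kac's walk on $SO(n)$ in [17]. We carry them out by the integration by parts of Malliavin calculus; see [5]. The nondegeneracy that this requires follows from the first stage.

**Lemma 5.1 (Smoothing).** *Let $f$ be smooth with values in $[0,1]$, and let $j\ge1$. There is a $C^1$ function $g$ on the sphere such that*
$$\|K_*^jf-g\|_\infty\le Cn^{3/2}r^{j/2},\qquad \|\nabla g\|_\infty\le Cj^2n^6 .$$

*Proof.* In this proof, $t$ ranges over the active moves of all $j$ epochs. Let $V$ be the product of all the matrices in these epochs, and $V_{<t}$ the product of those preceding move $t$. By (2.5), $1+\sum_tq_t\le jn$.

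Write $R_t=R_t^0e^{\vartheta_tJ_t}$, where $\vartheta_t$ is a uniform angle and $R_t^0$ is independently either the identity or a reflection of $E_t$. Put
$$A_t=V_{<t}^TJ_tV_{<t}\,x,\qquad \mathcal M=xx^T+\sum_tq_tA_tA_t^T .$$
Then $A_t\perp x$ and $\partial_{\vartheta_t}(Vx)=VA_t$.

Let $\Gamma$ be the linear map $v\mapsto V^Tv^{(j)}$ on $x^\perp$. By construction,
$$v-\Gamma v=\sum_t\frac{q_ty_tA_t}{(|A_t|^2+1/n)^{1/2}} .$$
For a unit vector $v\perp x$, (4.1) gives $\sum_tq_ty_t^2\le1$. By Cauchy–Schwarz,
$$1-\|\Gamma\|\le\langle v,v-\Gamma v\rangle\le\big(n\langle v,\mathcal Mv\rangle\big)^{1/2}.$$
So $\|\Gamma\|\le\frac12$ implies $\operatorname{tr}\mathcal M^{-1}\le4n^2$. Applying (4.2) to an orthonormal basis of $x^\perp$ gives
$$\mathbb P\big(\|\Gamma\|>\tfrac12\big)\le Cn^{3/2}r^{j/2}.$$

Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $\chi=\chi_0(\operatorname{tr}\mathcal M^{-1}/4n^2)$, with $\chi=0$ where $\mathcal M$ is singular. This is a smooth function of $x$ and the angles. The function
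$$g(x)=\mathbb E[\chi f(Vx)]$$
satisfies the first bound.

For a unit vector $v\perp x$, set $h_t=\chi q_t\langle A_t,\mathcal M^{-1}v\rangle$. Then $\sum_th_tA_t=\chi v$. Integrating by parts in each angle, with the schedules and the $R_t^0$ fixed, gives
$$\partial_vg(x)=\mathbb E\Big[\Big(\partial_v\chi-\sum_t\partial_{\vartheta_t}h_t\Big)f(Vx)\Big].$$
Let $\partial$ denote $\partial_v$ or any $\partial_{\vartheta_s}$. Then $|\partial A_t|\le2$ and $\|\partial\mathcal M\|\le4jn$. On the support of $\chi$ we have $\operatorname{tr}\mathcal M^{-1}\le8n^2$. It follows that
$$|\partial\chi|\le Cjn^3,\qquad |\partial_{\vartheta_t}h_t|\le Cq_tjn^5 .$$
These bounds are uniform over schedules, which justifies differentiating under the expectation. Summing over $t$ proves the second bound. ∎

*Proof of Theorem 1.1.* Suppose first that all the subspaces are planes. Take $f$ and $g$ as in Lemma 5.1, and apply (4.3) to $g$. The oscillation of $K_*^{2j}f$ on the sphere is then at most
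$$Cn^{3/2}r^{j/2}+Cj^2n^6(nr^j)^{1/4}\le Cn^7r^{j/8}.$$
Smooth functions with values in $[0,1]$ determine total variation distance, and $\pi$ is stationary. Since $d$ is nonincreasing and an epoch has at most $C\tau$ steps, the theorem follows for planes.

Now let $E$ have dimension at least three, and replace the refresh along $E$ by refreshes along $\ell$ independent uniform planes in $E$. The orthogonal groups of the planes in $E$ generate that of $E$. Hence the projections $\Phi_{E'}$, for planes $E'\subset E$, have the range of $\Phi_E$ as their common fixed space. By compactness, a uniform plane strictly contracts the orthogonal complement of that space in mean square.

So the product of the $\ell$ projections converges to $\Phi_E$ in mean square as $\ell\to\infty$. The plane case of the theorem, applied inside $E$, shows that the corresponding kernel converges to the refresh along $E$, uniformly in total variation.

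Make this replacement throughout each schedule, with $\ell$ depending on the length of the schedule. We obtain chains that use only planes and whose kernels converge uniformly to $K$. Eventually, $\tau$ of their steps contract traceless matrices by a factor $3/4$ in mean square. Their relaxation times are then at most $3\tau$. Apply the plane case and pass to the limit with $t$ fixed. ∎

## 6. Lower bounds

Write $\|\cdot\|_1$ for the trace norm.

**Lemma 6.1 (Second moments).** *In the setting of Theorem 1.2, $t_2\le4t_{\rm mix}$.*

*Proof.* Let $\mathcal TX=e^{t\mathcal L}X^\circ$. For a unit vector $x$, we have $\|\mathcal T(xx^T)\|_1\le2d(t)$. By the spectral theorem, $\mathcal T$ has norm at most $2d(t)$ with respect to the trace norm. Its adjoint has norm at most $2$, since $e^{t\mathcal L}$ is an average of orthogonal conjugations.

So the largest eigenvalue of $\mathcal T^*\mathcal T$ is at most $4d(t)$. For $t>4t_{\rm mix}$, submultiplicativity gives $d(t)\le1/16$, and hence $t\ge t_2$. ∎

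The next bound recovers the logarithm when the slow modes are spread out.

**Lemma 6.2 (Distinguishing statistic).** *Suppose that the schedule $\sigma$ is deterministic and consists of planes. For traceless symmetric $X$, put $Z_0=(\Phi_\sigma^*)^tX$. If $Z_0\neq0$, then*
$$d(t)\ge1-416\,\frac{|X|^2}{\|Z_0\|_1^2}.$$

*Proof.* The eigenvectors of $Z_0$ with nonnegative eigenvalues, or those with nonpositive eigenvalues, span a subspace of dimension $d_0\ge n/2$. Start the chain uniformly on the unit sphere of that subspace. Since $Z_0$ is traceless,
$$|\mathbb E\langle x_t,Xx_t\rangle|\ge\frac{\|Z_0\|_1}{2n}.$$

Given all the rotations, the state is always uniform on the sphere of a $d_0$-dimensional subspace. If $\Pi$ is the projection onto that subspace, then
$$\mathbb E\langle x,Zx\rangle^2=\frac{(\operatorname{tr}\Pi Z)^2+2|\Pi Z\Pi|^2}{d_0(d_0+2)}. \tag{6.1}$$

Consider the Doob martingale of $\langle x_t,Xx_t\rangle$, revealing $x_0$ and then one refresh at a time. By (6.1), its initial value has variance at most $2|Z_0|^2/d_0^2$. The increment at a refresh along $E$ is $\langle x,(Z-\Phi_EZ)x\rangle$, where $x$ is the new state and $Z$ is the backward evolution of $X$ to that moment.

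The matrix $Z-\Phi_EZ$ has rank at most four. By (6.1), the increment has second moment at most $6(|Z|^2-|\Phi_EZ|^2)/d_0^2$. These bounds telescope, so the total variance is at most $24|X|^2/n^2$.

Under $\pi$, the statistic has mean zero and variance at most $2|X|^2/n^2$. Apply Chebyshev's inequality at the midpoint of the two means. ∎

## 7. Related walks and applications

We begin with continuous time.

*Proof of Theorem 1.2.* The lower bound is Lemma 6.1. For the upper bound we may assume $t_2<\infty$. A time interval of length $t_2$, with Poisson points $(s_i,E_i)$, is one step of our chain. Its schedule has subspaces $e^{-s_iA}E_i$ and orthogonal matrix $e^{t_2A}$.

Let $X_s$ start from a traceless $X$, evolve by conjugation with the flow, and jump to $\Phi_EX_s$ at the Poisson points. Its mean is $\bar X_s=e^{s\mathcal L}X$. With $\mathcal E(X)=\int|X-\Phi_EX|^2\rho(dE)$,
$$\frac d{ds}\mathbb E|X_s|^2=-\mathbb E\,\mathcal E(X_s)\le-\mathcal E(\bar X_s)=\frac12\frac d{ds}|\bar X_s|^2 ,$$
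by convexity of $\mathcal E$. Thus $\mathbb E|X_{t_2}|^2\le\frac58|X|^2$, and so $\tau\le2$. Theorem 1.1 now gives $d(t)\le Cn^7e^{-ct/t_2}$.

If $A=0$, the semigroup is self-adjoint and $t_2=(\log2)/\gamma_2$. The bound on $d(t)$ shows that the spectral measure of each bounded mean-zero function is supported in $[c/t_2,\infty)$. These functions are dense among mean-zero functions, so $\gamma\ge c\gamma_2$. The inequality $\gamma\le\gamma_2$ is immediate. ∎

Next, fix a unitary matrix $U\in U(N)$, with $N\ge2$, and consider
$$\psi_{t+1}=U\operatorname{diag}(e^{i\vartheta_{t,1}},\dots,e^{i\vartheta_{t,N}})\,\psi_t$$
on the unit sphere of $\mathbb C^N$, with independent uniform phases. For the Hadamard matrix, such products appear in the study of designs and pseudorandomness [14, 9]. For the quantum baker map, the corresponding walk on the unitary group is studied in [19].

Let $T_{ij}=|U_{ij}|^2$. Let $t_U$ be the least $k\ge1$ such that $|T^kw|\le\frac12|w|$ whenever $\sum_jw_j=0$.

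**Corollary 7.1 (Random phases).** *For every $U$,*
$$t_U/4\le t_{\rm mix}\le Ct_U\log N .$$
*Suppose in addition that $T$ is circulant and that the largest modulus $\kappa$ of its nontrivial eigenvalues lies in $[\frac12,1)$. If $N$ exceeds an absolute constant, then $t_{\rm mix}$ is within absolute constant factors of $(1-\kappa)^{-1}\log N$.*

*Proof.* The schedule consists of the real planes $\mathbb Ce_1,\dots,\mathbb Ce_N$, followed by $U$. The product $\Phi_N\cdots\Phi_1$ is the orthogonal projection onto the matrices $\sum_jw_jP_j$. Conjugating by $U$ and projecting again sends $w$ to $Tw$. Hence $\tau\le t_U+1$, which gives the upper bound.

The mean intensities $\mathbb E|\psi_t(j)|^2$ evolve by $T$. The proof of Lemma 6.1, with the $\ell^1$ norm in place of the trace norm, gives the lower bound.

In the circulant case, $t_U\le C/(1-\kappa)$. Let $w$ be the real part of a unimodular multiple of a character whose eigenvalue has modulus $\kappa$. For a given $t$, the multiple can be chosen so that $(T^T)^tw$ has $\ell^1$ norm at least $N\kappa^t/2$. Lemma 6.2 with $X=\sum_jw_jP_j$ gives
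$$d(t)\ge1-\frac{832}{N\kappa^{2t}},$$
which is the matching lower bound. ∎

For the Fourier matrix, or any normalized complex Hadamard matrix, $t_U=1$. So $O(\log N)$ rounds bring every state close to uniform in total variation. This is the guarantee proved in [13] for the parallel Kac walk, obtained here with a fixed transform and no random permutations.

Finally, consider $N\ge2$ oscillators with energy $\frac12|p|^2+\frac12|\Omega q|^2$, where $\Omega$ is symmetric and positive definite. Let $\mathcal G$ be a connected graph on the oscillators. At rate one for each edge $ij$, rotate $(p_i,p_j)$ through a uniform angle. Unequal masses are included by using mass-weighted coordinates. This is a jump version of the noise in [1]; isolated networks with a related noise are studied in [12]. The noise does not act on the positions, which makes the process degenerate.

**Corollary 7.2 (Harmonic networks).** *Suppose that $\|\Omega\|$, $\|\Omega^{-1}\|$ and the degrees of $\mathcal G$ are at most $b$. Let $\gamma_{\mathcal G}$ be the spectral gap of the graph Laplacian. On each surface of positive energy, the mixing time to the microcanonical measure satisfies*
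$$t_{\rm mix}\le C(b)\,\gamma_{\mathcal G}^{-1}\log N .$$

*Proof.* Constants in this proof depend on $b$. In the coordinates $(\Omega q,p)$, the energy surface is a sphere and
$$A=\begin{pmatrix}0&\Omega\\-\Omega&0\end{pmatrix}.$$
By Theorem 1.2, it suffices to show that $t_2\le C/\gamma_{\mathcal G}$. We use a modified norm, as is standard in hypocoercivity [21].

Let $\dot X=\mathcal LX$, where $X$ is traceless with blocks $X_{11},X_{12},X_{22}$. The operator $\mathcal S=\sum_{\text{edges}}(1-\Phi_E)$ acts as follows:

- it annihilates $X_{11}$;
- it multiplies each entry of $X_{12}$, and each off-diagonal entry of $X_{22}$, by a number in $[1,2b]$;
- it acts on the diagonal of $X_{22}$ as half the graph Laplacian.

So $\mathcal E=\operatorname{tr}(X\,\mathcal SX)$ satisfies
$$\mathcal E\ge2|X_{12}|^2+c\gamma_{\mathcal G}|X_{22}^\circ|^2,\qquad |\mathcal SX|^2\le C\mathcal E .$$
Put $H=\Omega X_{22}-X_{11}\Omega$. Computing $AX-XA$ by blocks gives
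$$|\dot X_{12}-H|+|\dot X_{11}|+|\dot X_{22}|\le C\sqrt{\mathcal E}.$$
Hence $\frac d{dt}\langle X_{12},H\rangle\ge\frac12|H|^2-C\mathcal E$.

For a small constant $\eta>0$, the quantity $|X|^2-\eta\langle X_{12},H\rangle$ is therefore comparable to $|X|^2$, and its derivative is at most $-\mathcal E-\frac\eta2|H|^2$.

Since $X_{11}=(\Omega X_{22}-H)\Omega^{-1}$, the matrix $X$ lies within $C(|X_{12}|+|X_{22}^\circ|+|H|)$ of a multiple of the identity. As $X$ is traceless, this also bounds $|X|$. The derivative is thus at most $-c\gamma_{\mathcal G}|X|^2$, and $t_2\le C/\gamma_{\mathcal G}$ follows. ∎

For a path or a cycle, the bound is $O(N^2\log N)$ from every initial condition, however strongly the disorder localizes the normal modes.
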